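\documentclass[11pt]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newenvironment{proofof}[1]{%
  \noindent {\bf Proof of #1}\hspace{.1in}}%
  {\hspace*{\fill}$\Box$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\pr}{\mathbb P}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}

\begin{document}
\title{Connectivity for bridge-addable graph classes:\\ forests are extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A class $\cA$ of graphs is bridge-addable if joining two components of a graph in $\cA$ by an edge always gives a graph in $\cA$. Let $R_n$ be uniformly distributed over the graphs on $\{1,\ldots,n\}$ in such a class, and let $F_n$ be a uniform random forest on the same vertices. Chapuy and Perarnau (2019) showed that $R_n$ is connected with probability at least $e^{-\frac12+o(1)}$, which matches $F_n$ in the limit. For classes that are also closed under deleting bridges, McDiarmid (2016) gave a non-asymptotic bound in terms of smaller random forests.

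We prove the conjectured exact result: for every bridge-addable class and every $n$, the graph $R_n$ is at least as likely to be connected as $F_n$, and only the forests give equality. Indeed, the number of components of $R_n$ is stochastically at most that of $F_n$. We also prove McDiarmid's conjecture that the probability that $F_n$ is connected increases for $n \geq 4$. Hence $R_n$ is always connected with probability at least $\frac{8}{19}$, and this is best possible.
\end{abstract}

\section{Introduction} \label{sec.intro}

Call a class $\cA$ of graphs {\em bridge-addable} if $G+uv \in \cA$ whenever $G \in \cA$ and the vertices $u,v$ lie in distinct components of $G$. The notion is due to McDiarmid, Steger and Welsh~\cite{msw05}. A bridge-addable class is {\em bridge-alterable} if, in addition, deleting a bridge never takes us out of the class. The class $\cF$ of forests and the class of planar graphs have both properties, whereas the class of graphs with a perfect matching has only the first. Our graphs are labelled, and classes need not be closed under isomorphism.

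We follow the notation of~\cite{cmcd2016}. Thus $\cA_n$ consists of the members of $\cA$ with vertex set $[n]=\{1,\ldots,n\}$; and $R_n \in_u \cA$ says that $\cA_n$ is non-empty and $R_n$ is uniformly distributed over it. We write $\kappa(G)$ for the number of components of $G$, and $\cA_n^k$ for the set of graphs $G \in \cA_n$ with $\kappa(G)=k$. Throughout, $F_n \in_u \cF$.

R\'enyi~\cite{renyi59} proved that
\begin{equation} \label{eqn.renyi}
  \pr(F_n \mbox{ is connected}) \to e^{-\frac12} \quad \mbox{ as } n \to \infty.
\end{equation}
For an arbitrary bridge-addable class $\cA$ and $R_n \in_u \cA$, it was shown in~\cite{msw05} that
\begin{equation} \label{eqn.msw}
  \pr(R_n \mbox{ is connected}) \geq e^{-1} \quad \mbox{ for each } n,
\end{equation}
and it was conjectured in~\cite{msw06} that the right side may be replaced by $e^{-\frac12+o(1)}$. An exact version of that conjecture was proposed later; see Balister, Bollob\'as and Gerke~\cite[Conjecture 1.2]{bbg2010}, Addario-Berry, McDiarmid and Reed~\cite[Conjecture 5.1]{amr2012}, and McDiarmid~\cite{cmcd2012,cmcd2016}.

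\begin{conjecture} \label{conj.exact}
If $\cA$ is a bridge-addable class and $R_n \in_u \cA$, then
\[ \pr(R_n \mbox{ is connected}) \geq \pr(F_n \mbox{ is connected}). \]
\end{conjecture}

On the asymptotic side, the constant $e^{-1}$ was raised to $e^{-0.7983}$ by Balister, Bollob\'as and Gerke~\cite{bbg2008,bbg2010}, and to $e^{-2/3}$ by Norin~\cite{norin}. The value $e^{-\frac12}$ was reached for bridge-alterable classes by Addario-Berry, McDiarmid and Reed~\cite{amr2012} and by Kang and Panagiotou~\cite{kp2013}, and then for all bridge-addable classes by Chapuy and Perarnau~\cite{cp2019}. A non-asymptotic comparison with forests was obtained by McDiarmid~\cite{cmcd2016}. These last two results are the closest to Conjecture~\ref{conj.exact} that we know of.

\begin{theorem} \label{thm.old}
Let $\cA$ be a bridge-addable class and let $R_n \in_u \cA$.
\begin{itemize}
\item[(a)] {\rm \cite{cp2019}} As $n \to \infty$ we have $\pr(R_n \mbox{ is connected}) \geq e^{-\frac12+o(1)}$.
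\item[(b)] {\rm \cite{cmcd2016}} If $\cA$ is bridge-alterable, then for each $n$
\[ \pr(R_n \mbox{ is connected}) \geq \min_{0.48 n \leq t \leq n} \pr(F_t \mbox{ is connected}). \]
\end{itemize}
\end{theorem}

\noindent
In this paper we prove Conjecture~\ref{conj.exact} in full, as a consequence of a sharp inequality for each number of components.

\begin{theorem} \label{thm.main}
Let $\cA$ be a bridge-addable class, let $n \geq 1$, and let $R_n \in_u \cA$. Then
\begin{equation} \label{eqn.ratio}
  \frac{|\cA_n^{k+1}|}{|\cF_n^{k+1}|} \leq \frac{|\cA_n^{k}|}{|\cF_n^{k}|}
  \quad \mbox{ for each } k=1,\ldots,n-1.
\end{equation}
Consequently $\pr(\kappa(R_n) \leq k) \geq \pr(\kappa(F_n) \leq k)$ for each $k$. In particular
\begin{equation} \label{eqn.main}
  \pr(R_n \mbox{ is connected}) \geq \pr(F_n \mbox{ is connected}),
\end{equation}
and equality holds in~(\ref{eqn.main}) if and only if $\cA_n=\cF_n$.
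\end{theorem}

\noindent
This contains part (b) of Theorem~\ref{thm.old}, and by~(\ref{eqn.renyi}) it gives a new and elementary proof of part (a). It also gives an exact form of Chapuy and Perarnau's result~\cite{cp2019} that, asymptotically, $\kappa(R_n)-1$ is stochastically at most a Poisson random variable with mean $\frac12$.

The final section contains two further results. We prove Conjecture 3.2 of~\cite{cmcd2016}, that $\pr(F_n \mbox{ is connected})$ increases for $n \geq 4$; it follows that the best possible constant in~(\ref{eqn.msw}) is $\frac{8}{19}$. We also show that a uniform random forest with $m$ edges can be coupled to lie inside one with $m+1$ edges, which answers a question of Martin and Yeo~\cite{my2018}.

\section{Proof of Theorem~\ref{thm.main}} \label{sec.proof}

The proof rests on two lemmas. As in~\cite{bbg2008,bbg2010,norin}, we put weights on the edges of trees and count in two ways. The main new point is the first lemma, which provides weights for which both counts are exact. Its recursive construction was suggested by the method of Luczak and Winkler~\cite{lw2004} for growing a uniform random tree one leaf at a time.

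Let $|T|$ be the number of vertices of a tree $T$. If $S$ and $U$ are vertex-disjoint trees, with $v \in V(S)$ and $u \in V(U)$, then $S+U+uv$ denotes the tree formed by joining them with the edge $uv$.

\begin{lemma} \label{lem.weights}
There are weights $W_T(e) \geq 0$, defined for each tree $T$ and each edge $e$ of $T$, such that
\begin{equation} \label{eqn.W1}
  \sum_{e \in E(T)} W_T(e) = \binom{|T|}{2}
\end{equation}
for each tree $T$, and
\begin{equation} \label{eqn.W2}
  \sum_{v \in V(S)} \sum_{u \in V(U)} W_{S+U+uv}(uv) = |S|^2 - |S|\,|U| + |U|^2
\end{equation}
for each pair of vertex-disjoint trees $S$ and $U$.
\end{lemma}

Call a sequence of vertices of a forest $F$ {\em separated} if its terms lie in pairwise distinct components, and let $s_r(F)$ be the number of separated sequences of length $r$. Thus $s_0(F)=1$ (even if $F$ has no vertices), $s_1(F)$ is the number of vertices, and $s_r(F)=0$ for $r>\kappa(F)$.

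\begin{lemma} \label{lem.ineq}
Let $1 \leq k<n$, let $\cB \subseteq \cF_n$ be bridge-addable, and for $r \geq 0$ let
\[ P_r = \sum_{G \in \cB_n^k} s_r(G) \quad \mbox{ and } \quad Q_r = \sum_{F \in \cB_n^{k+1}} s_r(F). \]
Then for each $r=1,\ldots,k$ the quantities
\begin{align*}
  L_r &= (n-r)P_r - P_{r+1} - 2(k-r+1)\,n\,Q_r + (2k-r+2)\,Q_{r+1},\\
  M_r &= 2P_r - 2(k-r+1)P_{r-1} - Q_{r+1}
\end{align*}
are non-negative. If $\cB=\cF_n$ then they are all zero.
\end{lemma}

We first deduce the theorem, and then prove the lemmas.
\medskip

\begin{proofof}{Theorem~\ref{thm.main}}
Fix $k$ with $1 \leq k<n$. We start by proving~(\ref{eqn.ratio}) for a bridge-addable set $\cB \subseteq \cF_n$. The plan is to find a positive combination of the $L_r$ and $M_r$ in which only $P_0$, $P_1$ and $Q_1$ survive.

Set $\alpha_k=1$ and $\alpha_{k+1}=\beta_{k+1}=\gamma_{k+1}=0$, and for $r=k,k-1,\ldots,1$ in turn let
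\begin{align*}
  \beta_r &= (r+2)\alpha_r + 2(k-r)(\beta_{r+1}+\gamma_{r+1}),\\
  \gamma_r &= 2\alpha_r + 2(k-r)\gamma_{r+1},\\
  \alpha_{r-1} &= n\alpha_r+\beta_r+\gamma_r.
\end{align*}
These numbers depend only on $n$ and $k$, and those with index at most $k$ are positive. Hence by Lemma~\ref{lem.ineq}
\[ \Sigma := \sum_{r=1}^{k} (\alpha_r L_r + \beta_r M_r) \geq 0, \]
with equality when $\cB=\cF_n$.

For $1 \leq r \leq k$, the coefficient of $Q_{r+1}$ in $\Sigma$ is
\begin{align*}
  & (2k-r+2)\alpha_r - \beta_r - 2(k-r)n\alpha_{r+1}\\
  & \qquad = 2(k-r)\,(\alpha_r - n\alpha_{r+1} - \beta_{r+1} - \gamma_{r+1}) \; = \; 0.
\end{align*}
Also $\beta_r-\gamma_r = r\alpha_r+2(k-r)\beta_{r+1}$, and so
\[ (n-r)\alpha_r + 2\beta_r - 2(k-r)\beta_{r+1} = n\alpha_r+\beta_r+\gamma_r = \alpha_{r-1}. \]
For $r=1$ the left side here is the coefficient of $P_1$ in $\Sigma$. For $2 \leq r \leq k$ the coefficient of $P_r$ is the left side minus $\alpha_{r-1}$ (the extra term comes from $L_{r-1}$), and so it is zero. Finally $P_{k+1}=0$. Therefore
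\begin{align*}
  \Sigma &= \alpha_0 P_1 - 2k\beta_1 P_0 - 2kn\alpha_1 Q_1\\
  &= (n\alpha_0-2k\beta_1)\,|\cB_n^k| - 2kn^2\alpha_1\,|\cB_n^{k+1}|.
\end{align*}
Thus $|\cB_n^{k+1}| \leq c\,|\cB_n^k|$, where $c=(n\alpha_0-2k\beta_1)/(2kn^2\alpha_1)$ does not depend on $\cB$. Since equality holds for $\cB=\cF_n$, we have $c=|\cF_n^{k+1}|/|\cF_n^k|$. This proves~(\ref{eqn.ratio}) for sets of forests.
\smallskip

To pass to a general class $\cA$ we use the reduction in Lemma 2.1 of~\cite{bbg2008}, and give the details for completeness. Let $b(G)$ be the spanning subgraph of $G$ formed by the edges that are not bridges. Fix a bridgeless graph $H$ on $[n]$, and a forest $H_0$ consisting of a spanning tree of each component of $H$. For each $G \in \cA_n$ with $b(G)=H$, let $\phi(G)$ consist of $H_0$ together with the bridges of $G$.

No cycle of $G$ uses a bridge, so $\phi(G)$ is a forest. Its components have the same vertex sets as those of $G$, and $\phi$ is injective since $G=\phi(G) \cup H$. If $e$ joins two components of $G$, then $G+e \in \cA_n$, $b(G+e)=H$ and $\phi(G+e)=\phi(G)+e$. So the image of $\phi$ is a bridge-addable set of forests, and it satisfies~(\ref{eqn.ratio}). Summing over $H$ gives~(\ref{eqn.ratio}) for $\cA$.
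\smallskip

We now know that $a_k=|\cA_n^k|/|\cF_n^k|$ is non-increasing in $k$. Hence for $1 \leq k \leq n$
\[ \sum_{i \leq k}|\cA_n^i| \cdot \sum_{j>k}|\cF_n^j| \; \geq \; \sum_{i \leq k}|\cF_n^i| \cdot \sum_{j>k}|\cA_n^j|, \]
which rearranges to $\pr(\kappa(R_n) \leq k) \geq \pr(\kappa(F_n) \leq k)$. The case $k=1$ is~(\ref{eqn.main}). If equality holds there, then $a_1=\cdots=a_n$, and the common value is positive as $\cA_n$ is non-empty. So $\cA_n$ contains the edgeless graph, which shows both that $\cF_n \subseteq \cA_n$ and that $a_n=1$. Thus $|\cA_n|=|\cF_n|$, and $\cA_n=\cF_n$.
\end{proofof}
\bigskip

\begin{proofof}{Lemma~\ref{lem.weights}}
We first define weights $w_T(e) \geq 0$ for {\em rooted} trees $T$, by recursion on $m=|T|$. If $m=1$ there is nothing to define, so let $m \geq 2$. A {\em root edge} is an edge incident with the root. Deleting a root edge $f$ leaves a tree $X$ containing the root and a second tree $Y$; we root each of them at its end of $f$. With $a=|X|$ and $b=|Y|$, let
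\[ c_T(f,e) = \begin{cases}
   a & \mbox{ if } e=f,\\
   b\, w_X(e) & \mbox{ if } e \in E(X),\\
   (m+a)\, w_Y(e) + a & \mbox{ if } e \in E(Y).
\end{cases} \]
Now define
\begin{equation} \label{eqn.wdef}
  w_T(e) = \frac{1}{m-1} \sum_{f} c_T(f,e),
\end{equation}
where the sum is over the root edges $f$ of $T$. Note that the values $b$ for the different root edges add up to $m-1$.

We shall establish two identities. The first is that
\begin{equation} \label{eqn.w1}
  \sum_{e \in E(T)} w_T(e) = \binom{m}{2}.
\end{equation}
This is trivial for $m=1$. For $m \geq 2$ and a root edge $f$, induction and $m=a+b$ give
\begin{align*}
  \sum_{e \in E(T)} c_T(f,e)
  &= a + b\binom{a}{2} + (2a+b)\binom{b}{2} + a(b-1)\\
  &= \frac{b}{2}\,\big(a^2+2ab+b^2-a-b\big) \; = \; b\binom{m}{2}.
\end{align*}
Summing over $f$ and dividing by $m-1$ yields~(\ref{eqn.w1}).

For the second identity, fix a tree $U$ with $j$ vertices and a vertex $u$ of $U$. Let $S$ be a rooted tree with $i$ vertices, disjoint from $U$. For $v \in V(S)$ let $T_v=S+U+uv$, with the same root as $S$. We claim that
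\begin{equation} \label{eqn.w2}
  \sum_{v \in V(S)} w_{T_v}(uv) = \frac{i^2}{j}.
\end{equation}
We use induction on $i$. Let $m=i+j$. By~(\ref{eqn.wdef}), $m-1$ times the left side of~(\ref{eqn.w2}) is the sum of $c_{T_v}(f,uv)$ over all $v \in V(S)$ and all root edges $f$ of $T_v$. The case $f=uv$ arises just once, when $v$ is the root of $S$, and it contributes~$i$.

In every other term $f$ is a root edge of $S$ (there are no such terms if $i=1$). Fix such an edge $f$. Suppose that it splits $S$ into the rooted trees $X$ and $Y$, where $X$ contains the root of $S$, and let $x=|X|$ and $y=|Y|$. If $v \in V(X)$ then $f$ splits $T_v$ into $X+U+uv$ and $Y$, so
\[ c_{T_v}(f,uv) = y\, w_{X+U+uv}(uv). \]
If $v \in V(Y)$ then $f$ splits $T_v$ into $X$ and $Y+U+uv$, so
\[ c_{T_v}(f,uv) = (m+x)\, w_{Y+U+uv}(uv) + x. \]
Apply the induction hypothesis to $X$ and to $Y$. Since $x+y=i$ and $x+y+j=m$, the total contribution of $f$ is
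\[ y\,\frac{x^2}{j} + (m+x)\frac{y^2}{j} + xy
   \; = \; \frac{y}{j}\,\big(x(x+y+j)+my\big) \; = \; \frac{m i}{j}\; y. \]
The values $y$ add up to $i-1$, and so
\[ (m-1)\sum_{v \in V(S)} w_{T_v}(uv) = i + \frac{mi}{j}\,(i-1)
   = \frac{i}{j}\,(j+mi-m) = (m-1)\,\frac{i^2}{j}. \]
This proves~(\ref{eqn.w2}).

Finally, for an unrooted tree $T$, let $W_T(e)$ be the average of $w_T(e)$ over the $|T|$ choices of root. Then~(\ref{eqn.W1}) follows from~(\ref{eqn.w1}). For~(\ref{eqn.W2}), let $|S|=i$ and $|U|=j$. For a fixed root in $S$, the sum of $w_{S+U+uv}(uv)$ over all $u$ and $v$ is $j \cdot i^2/j=i^2$, by~(\ref{eqn.w2}). By symmetry, for a fixed root in $U$ the sum is $j^2$. Hence the left side of~(\ref{eqn.W2}) equals
\[ \frac{i \cdot i^2+j \cdot j^2}{i+j} = i^2-ij+j^2, \]
as required.
\end{proofof}
\bigskip

For example, the weights $W$ along a path with three edges are $\frac52,1,\frac52$, and each edge of a star with three edges has weight $2$. Thus~(\ref{eqn.W2}) reads $\frac52+2+\frac52=7$ when $(|S|,|U|)=(3,1)$, and $1+1+1+1=4$ when $|S|=|U|=2$.
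\bigskip

\begin{proofof}{Lemma~\ref{lem.ineq}}
If $T$ is a component of a forest $F$, let $F-T$ be the forest formed by the other components. For any forest $F$ and any $r \geq 1$ we have, summing over the components $T$ of $F$,
\begin{align}
  \sum_T s_{r-1}(F-T) &= (\kappa(F)-r+1)\, s_{r-1}(F), \label{eqn.s0}\\
  \sum_T |T|\, s_{r-1}(F-T) &= s_r(F), \label{eqn.s1}\\
  r \sum_T |T|^2\, s_{r-1}(F-T) &= |V(F)|\, s_r(F) - s_{r+1}(F). \label{eqn.s2}
\end{align}
Indeed, (\ref{eqn.s0}) holds since a separated sequence of length $r-1$ misses exactly $\kappa(F)-r+1$ components. For~(\ref{eqn.s1}), classify the separated sequences of length $r$ by the component containing the last term. Each side of~(\ref{eqn.s2}) counts the sequences $(v_1,\ldots,v_r,v)$ such that $(v_1,\ldots,v_r)$ is separated and $v$ shares a component with one of the $v_i$.

Now fix $r$ with $1 \leq r \leq k$. Suppose that we are given weights $\omega_T(e) \geq 0$ on the edges of every tree $T$, and write
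\[ \omega(T)=\sum_{e \in E(T)}\omega_T(e), \qquad
   \omega(S,U)=\sum_{v \in V(S)}\sum_{u \in V(U)}\omega_{S+U+uv}(uv). \]
To each pair $(G,e)$ with $G \in \cB_n^k$ and $e \in E(G)$ assign the value $\omega_T(e)\,s_{r-1}(G-T)$, where $T$ is the component of $G$ containing $e$. If $F \in \cB_n^{k+1}$ and $e$ joins two components of $F$, then $(F+e,e)$ is such a pair, because $\cB$ is bridge-addable. The map $(F,e) \mapsto (F+e,e)$ is injective, and it is a bijection if $\cB=\cF_n$. Since the values are non-negative,
\begin{equation} \label{eqn.count}
  \sum_{F \in \cB_n^{k+1}} \sum_{(S,U)} \omega(S,U)\, s_{r-1}(F-S-U)
  \; \leq \; 2 \sum_{G \in \cB_n^k} \sum_T \omega(T)\, s_{r-1}(G-T),
\end{equation}
with equality if $\cB=\cF_n$. Here $T$ runs over the components of $G$, and $(S,U)$ runs over the {\em ordered} pairs of distinct components of $F$, which accounts for the factor~2.

First take every weight to be 1, so that $\omega(T)=|T|-1$ and $\omega(S,U)=|S|\,|U|$. Two applications of~(\ref{eqn.s1}) give
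\begin{equation} \label{eqn.SU}
  \sum_{(S,U)} |S|\,|U|\, s_{r-1}(F-S-U) = s_{r+1}(F),
\end{equation}
so the left side of~(\ref{eqn.count}) is $Q_{r+1}$. By~(\ref{eqn.s0}) and~(\ref{eqn.s1}), the right side is $2P_r-2(k-r+1)P_{r-1}$. Thus the right side minus the left side is $M_r$.

Next take $\omega_T(e)=r\,W_T(e)$, with $W$ as in Lemma~\ref{lem.weights}. Then $2\,\omega(T)=r(|T|^2-|T|)$, so by~(\ref{eqn.s1}) and~(\ref{eqn.s2}) the right side of~(\ref{eqn.count}) is $(n-r)P_r-P_{r+1}$. For the left side, let $F \in \cB_n^{k+1}$. Applying~(\ref{eqn.s0}) to each forest $F-S$, which has $k$ components, and then using~(\ref{eqn.s2}), we find that
\begin{align*}
  r\sum_{(S,U)} (|S|^2+|U|^2)\, s_{r-1}(F-S-U)
  &= 2(k-r+1)\; r \sum_S |S|^2\, s_{r-1}(F-S)\\
  &= 2(k-r+1)\big(n\,s_r(F)-s_{r+1}(F)\big).
\end{align*}
Subtract $r$ times~(\ref{eqn.SU}) and sum over $F$. By~(\ref{eqn.W2}), this shows that the left side of~(\ref{eqn.count}) is
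\[ 2(k-r+1)\,n\,Q_r - (2k-r+2)\,Q_{r+1}. \]
So this time the right side minus the left side is $L_r$, and the lemma follows.
\end{proofof}

\section{Concluding Remarks} \label{sec.concl}

In view of Theorem~\ref{thm.main}, finding the best constant in~(\ref{eqn.msw}) is a question about forests alone. The next result was conjectured by McDiarmid~\cite{cmcd2016}, who reported there that he and Cologne-Brookes had proved it for sufficiently large $n$ by analytic methods. The equality case of Lemma~\ref{lem.ineq} leads to a short proof for all $n$.

\begin{theorem} \label{thm.incr}
For each $n \geq 4$,
\[ \pr(F_n \mbox{ is connected}) < \pr(F_{n+1} \mbox{ is connected}). \]
\end{theorem}

\begin{proof}
Let $\rho_j(n)=|\cF_n^{j+1}|/|\cF_n^1|$ and $g(n)=\sum_{j \geq 0}\rho_j(n)$. Then $F_n$ is connected with probability $1/g(n)$, so we must show that $g(n)>g(n+1)$.

Apply Lemma~\ref{lem.ineq} with $\cB=\cF_n$ and $r=1$, where $1 \leq k<n$. The equation $M_1=0$ says that $Q_2=2(n-k)|\cF_n^k|$. The same equation for $k-1$ gives $P_2=2(n-k+1)|\cF_n^{k-1}|$, where both sides are zero if $k=1$. So the equation $L_1=0$ becomes
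\begin{equation} \label{eqn.rec}
  2kn^2\,|\cF_n^{k+1}| = \big(n^2+(4k+1)n-2k(2k+1)\big)|\cF_n^k| - 2(n-k+1)|\cF_n^{k-1}|.
\end{equation}
From this recurrence, or from the values of $|\cF_n|$ in~\cite{oeis}, we obtain the following table (to three decimal places).
\[ \begin{array}{c|cccccc}
  n & 4 & 5 & 6 & 7 & 8 & 9\\
  g(n) & 2.375 & 2.328 & 2.262 & 2.199 & 2.144 & 2.096\\ \hline
  n & 10 & 11 & 12 & 13 & 14 & 15\\
  g(n) & 2.056 & 2.022 & 1.993 & 1.967 & 1.945 & 1.926
\end{array} \]
This settles the cases $4 \leq n \leq 14$.

For larger $n$, define rational functions $h_k$ by $h_0=1$ and
\[ h_k(x) = 1+(4k+1)x-2k(2k+1)x^2 - \frac{q_k(x)}{h_{k-1}(x)} \quad \mbox{ for } k \geq 1, \]
where $q_k(x)=4(k-1)x\,(1-(k-1)x)$. By~(\ref{eqn.rec}) and induction on $k$, we have $h_k(1/n)=2k\,|\cF_n^{k+1}|/|\cF_n^k|$ for $1 \leq k<n$. Hence
\begin{equation} \label{eqn.prod}
  \rho_j(n)=\prod_{k=1}^{j}\frac{h_k(1/n)}{2k} \quad \mbox{ for } 0 \leq j<n.
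\end{equation}

We claim that, for each $k \geq 1$, we have $h_k \geq 1$ and $h_k' \geq 0$ on the interval $[0,\frac{1}{4k-1}]$. On this interval $q_k \geq 0$ and $q_k' \geq 0$; and $h_{k-1} \geq 1$ and $h_{k-1}' \geq 0$, trivially if $k=1$ and by induction otherwise. So $(q_k/h_{k-1})' \leq q_k'$, and
\[ h_k'(x) \geq 4k+1-4k(2k+1)x-q_k'(x) = 5-(20k-8)x>0. \]
Since $h_k(0)=1$, the claim follows.

Now let $n \geq 15$, and let $K \geq 5$ be the integer with $4K-5 \leq n \leq 4K-2$. By the claim and~(\ref{eqn.prod}), $\rho_j(n) \geq \rho_j(n+1)$ for each $j<K$. Since $h_1(x)=1+5x-6x^2$, for $j=1$ we have more precisely
\begin{equation} \label{eqn.gain}
  \rho_1(n)-\rho_1(n+1) = \frac{5-\frac{6}{n}-\frac{6}{n+1}}{2n(n+1)} > \frac{2.1}{(4K-2)(4K-1)}.
\end{equation}
It remains to bound the terms $\rho_j(n+1)$ with $j \geq K$. Apply~(\ref{eqn.rec}) with $n+1 \geq 16$ in place of $n$, and discard the negative terms. This gives
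\[ \rho_k(n+1) \leq \frac{4k+17}{32k}\,\rho_{k-1}(n+1) \]
for $1 \leq k \leq n$, and the same bound is trivial for $k>n$. The factors for $k=1,\ldots,5$ have product less than $0.00462$, and each later factor is less than $\frac29$. Therefore
\begin{equation} \label{eqn.tail}
  \sum_{j \geq K}\rho_j(n+1) < 0.00462 \cdot \frac97 \left(\frac29\right)^{K-5} < 0.006 \left(\frac29\right)^{K-5}.
\end{equation}
For $K=5$ the right side of~(\ref{eqn.gain}) is $2.1/342>0.006$, and increasing $K$ by 1 multiplies it by more than $\frac12$. So it always exceeds the right side of~(\ref{eqn.tail}), and $g(n)>g(n+1)$.
\end{proof}

For $n=1,2,3,4$ the forest $F_n$ is connected with probability $1,\frac12,\frac37,\frac{8}{19}$ respectively. Hence Theorems~\ref{thm.main} and~\ref{thm.incr} give the sharp form of~(\ref{eqn.msw}).

\begin{corollary} \label{cor.const}
If $\cA$ is bridge-addable and $R_n \in_u \cA$, then
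\[ \pr(R_n \mbox{ is connected}) \geq \frac{8}{19}, \]
with equality if and only if $n=4$ and $\cA_4=\cF_4$.
\end{corollary}

Theorem~\ref{thm.main} also has a consequence for random forests themselves. Let $F(n,m)$ be uniformly distributed over the forests on $[n]$ with $m$ edges, and let $F(n,p)$ be the binomial random graph $G(n,p)$ conditioned to have no cycle. Martin and Yeo~\cite{my2018} asked whether these random forests are stochastically increasing in $m$ and in $p$. Both are.

\begin{corollary} \label{cor.coupling}
For each $n$ there is a coupling in which
\[ F(n,0) \subset F(n,1) \subset \cdots \subset F(n,n-1). \]
Also, if $0<p<p'<1$ then there is a coupling in which $F(n,p) \subseteq F(n,p')$.
\end{corollary}

\begin{proof}
Let $1 \leq k<n$. Form a bipartite graph with $|\cF_n^k|$ copies of each forest in $\cF_n^{k+1}$ on one side, $|\cF_n^{k+1}|$ copies of each forest in $\cF_n^k$ on the other side, and adjacency given by containment. The two sides have the same size. For each $\cS \subseteq \cF_n^{k+1}$, the forests on $[n]$ which contain a member of $\cS$ form a bridge-addable set. The inequalities~(\ref{eqn.ratio}) for these sets give Hall's condition, so there is a perfect matching. A uniformly random edge of the matching couples $F(n,n-k-1)$ inside $F(n,n-k)$. Using these couplings as the steps of a Markov chain proves the first statement.

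Conditional on having $m$ edges, $F(n,p)$ is distributed as $F(n,m)$. The probability that it has $m$ edges is proportional to $|\cF_n^{n-m}|\,(p/(1-p))^m$, so its number of edges is stochastically increasing in $p$. Thus the second statement follows from the first.
\end{proof}

Finally, our bounds concern the number of components rather than their sizes. For a bridge-addable class, the expected number of vertices of $R_n$ outside a largest component is less than 2, while for $F_n$ it tends to 1; see~\cite{cmcd2012}, where related conjectures are made. The arguments here do not decide whether the forests maximise this expectation for every $n$.

\end{document}
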